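\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[hmargin=3.3cm,vmargin=3.5cm]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\EL}{\mathrm{EL}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\FP}{\mathrm{FP}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Lk}{\mathrm{Lk}}
\newcommand{\sr}{\mathrm{sr}}
\newcommand{\lra}{\longrightarrow}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\title{Uniform vanishing of unitary cohomology}
\author{Claude}
\date{Autonomous unpublished manuscript}

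\begin{document}

\begin{abstract}
We prove a vanishing theorem for the cohomology of elementary matrix groups over finitely generated rings with unitary coefficients, in a range which is independent of the representation. It shows that the universal lattices $\SL_n(\Z[x_1,\dots,x_r])$ have higher property (T) in large rank, and it produces infinite groups with no unitary cohomology in any positive degree. One of these groups is not of type $\FP_2(\Q)$. This answers in the negative Kazhdan's question whether property $(T_d)$ implies type $\FP_d(\Q)$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{Two instances of the main theorem}

A countable group has Kazhdan's property (T) if and only if its first cohomology vanishes with coefficients in every unitary representation. Following Bader--Sauer \cite{BS23}, we say that $G$ has \emph{property $(T_d)$} if
\[ H^q(G;M)=0 \qquad\text{for } 1\le q\le d \]
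whenever $M$ is a unitary representation with $M^G=0$. It has \emph{property $[T_d]$} if this holds for all unitary $M$. For $d\ge 2$ few examples are known beyond lattices in semisimple groups; see the survey \cite{BS25}.

In this paper we carry the approach of Miller--Patzt--Petersen--Randal-Williams \cite{MPPRW} to uniform twisted homological stability over from algebraic to unitary coefficients. The outcome is a general criterion for the group $\EL_n(R)$ generated by the elementary matrices to have property $(T_d)$. We begin with two cases of it. Rings are always associative, unital and nonzero.

\subsubsection{Universal lattices}

Let $R$ be a finitely generated ring. For $n\ge3$ the group $\EL_n(R)$ has property (T). This is due to Shalom and Vaserstein for commutative $R$ (see \cite{Sha06}), and to Ershov--Jaikin-Zapirain \cite{EJ10} in general. We extend it to higher degrees when the Bass stable rank $\sr(R)$ is finite, as it is for every finitely generated commutative ring.

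\begin{thm}\label{thmA}
There is an absolute constant $C$ with the following property. Let $R$ be a ring of finite stable rank which is generated by $r$ elements, let $d\geq 1$, and let $n\ge C(d^2+r+\sr(R))$. Then $\EL_n(R)$ has property $(T_d)$. It has property $[T_d]$ if and only if $K_q(R)$ is torsion for $2\le q\le d$.
\end{thm}

The group $\SL_n(\Z[x_1,\dots,x_r])$ is generated by elementary matrices for $n\geq 3$ \cite{Sus77}. So it has property $(T_d)$ once $n$ exceeds a fixed multiple of $d^2+r$. By Shapiro's lemma, all of its finite-index subgroups then have the same rational cohomology in degrees $\le d$.

The best previous result is that of \cite{BS23}, which treats arithmetic groups and gives $(T_{n-2})$ for $\SL_n(\Z)$. As far as we know, Theorem \ref{thmA} is new already for $R=\Z[x]$ and $d=2$.

\subsubsection{Leavitt algebras}

Let $L$ be the Leavitt algebra over $\Z$, with generators $s_1,s_2,t_1,t_2$ and relations
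\[ t_is_j=\delta_{ij},\qquad s_1t_1+s_2t_2=1. \]
If $R=A\otimes L$, then $R\cong R^2$ as a right module, and the groups $\EL_n(R)$ with $n\ge 3$ are all isomorphic. A statement about large $n$ therefore becomes a statement about a single group.

\begin{thm}\label{thmB}
For every finitely generated ring $A$, the group $\EL_3(A\otimes L)$ has property $(T_d)$ for all $d$. If $A$ is $\Z$ or $\F_p$, then this group is isomorphic to the unit group $(A\otimes L)^\times$, and it has property $[T_d]$ for all $d$.
\end{thm}

Thus $L^\times$ is an infinite group whose unitary cohomology vanishes in every positive degree, just as for a finite group. We know of no earlier infinite group with $(T_d)$ for all $d$. Letting $A$ be a group ring, we also obtain the following.

\begin{cor}\label{corC}
Every countable group embeds in a finitely generated group which has property $(T_d)$ for all $d$.
\end{cor}

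\subsection{Application to a question of Kazhdan}

A group is of type $\FP_d(\Q)$ if its trivial module $\Q$ has a projective resolution which is finitely generated in degrees $\le d$. Type $\FP_1(\Q)$ means finite generation, which is a consequence of property (T). Kazhdan asked whether the higher analogue holds, and the problem is recorded as open in \cite[Question 20]{BS25}:
\begin{center}
\emph{does property $(T_d)$ imply type $\FP_d(\Q)$?}
\end{center}
The closest earlier result is that $[T_2]$ does not imply finite presentability \cite[Example 19]{BS25}, but the groups which show this are of type $\FP_\infty(\Q)$. We prove that the answer is negative for every $d\ge2$, even under the strongest hypothesis of this kind.

\begin{thm}\label{thmD}
There is a finitely generated group which has property $[T_d]$ for all $d$, and which is not of type $\FP_2(\Q)$.
\end{thm}

The group is $\EL_3(A\otimes L)$, for an explicit triangular ring $A$ modelled on a construction of Abels \cite{Abe79}. The application is possible because our proofs use no finiteness property beyond finite generation. In particular, they do not use harmonic cochains.

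\subsection{Work of Garland and of Bader--Sauer}

Higher property (T) originates in Garland's theorem \cite{Gar73} on lattices in $p$-adic groups. His method was extended to other groups acting on buildings by Dymara--Januszkiewicz \cite{DJ02}. The property $[T_2]$ later found applications to group stability \cite{DGLT20}. Bader--Sauer \cite{BS23} proved that lattices in simple Lie groups have $(T_d)$ for $d$ below the rank, and Banach coefficients are studied in \cite{BBBS26}. All of this work relies on a building or on an ambient locally compact group, and neither is available for a general ring.

In degree one there are arguments which exploit large rank instead, such as \cite{KKN21} and the recent criterion of Fournier-Facio--Sauer--Schesler \cite{FSS26}. Our method also exploits large rank. It takes property (T) as an input, with the Kazhdan constants of \cite{EJ10}.

\subsection{The main theorem}

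In \cite{MPPRW} one has a family of groups $\Gamma_n$ mapping onto arithmetic groups $Q_n$, and one wants a stable range which is valid for a whole class of coefficients at once. The idea there is to induct on the degree, treating all restrictions of the coefficients simultaneously. Each restriction splits into a trivial part and a part which, by Borel's theorem, has no homology in a range. The induction is driven by two highly connected destabilisation complexes, one for $\Gamma_n$ and one for $Q_n$.

Unitary representations are also closed under restriction, and they split in the same way. There is no quotient group $Q_n$ in our setting. Its role is taken by the functor of invariant vectors, and the role of its destabilisation complex by a complex
\begin{equation}\label{eq:intro}
M^{\Gamma_{n-1}}\lra \bigl(M^{\Gamma_{n-2}}\bigr)^{\mathrm{sgn}}\lra \bigl(M^{\Gamma_{n-3}}\bigr)^{\mathrm{sgn}}\lra\cdots .
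\end{equation}
Our main result, Theorem \ref{thm:main}, rests on three facts.
\begin{enumerate}[(a)]
\item The destabilisation complexes of the groups $\GL_n(R)$ are highly acyclic. This is taken as an axiom.
\item The complex \eqref{eq:intro} is exact in a range which does not depend on $M$. We deduce this from the Kazhdan constants, by a form of Garland's method.
\item If $M$ has no invariant vectors, then lowering the rank by $3(d+1)$ induces the zero map on $H^d(-;M)$.
\end{enumerate}
Facts (a) and (b) correspond to the two connectivity hypotheses of \cite{MPPRW}. We feed them into the ordinary equivariant spectral sequence, and do not need the $E_2$-algebra formalism used there. They show that restriction is injective.

Fact (c) is the new step. For algebraic representations, branching rules control when trivial summands first appear. A unitary representation may acquire invariant vectors as soon as the rank drops by one. We deal with this by playing two opposite parabolic subgroups against each other.

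\subsection{Sharpness}

The range in Theorem \ref{thmA} is quadratic in $d$, so for $R=\Z$ it is much weaker than that of \cite{BS23}. We expect a linear range to hold, but have not proved this. The loss comes from fact (c), which is used once in each degree. We also do not know whether some hypothesis on $R$ beyond finite generation is necessary.

\section{A general theorem for propagating vanishing}\label{sec:general}

In this section we prove the main theorem under two axioms on the ring. They are checked in Sections \ref{sec:leavitt} and \ref{sec:verify}.

\subsection{Formulation}

Modules over $R$ are right modules.

\begin{defn}
A \emph{frame} in an $R$-module $P$ is a finite set of pairs $(v_i,f_i)\in P\times \Hom_R(P,R)$ such that $f_i(v_j)=\delta_{ij}$. Its \emph{complement} is $\bigcap_i\ker f_i$. The \emph{standard frame} in $R^n$ is given by the standard basis and its dual. We let $X_n$ be the simplicial complex whose simplices are the $\GL_n(R)$-translates of nonempty subsets of the standard frame.
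\end{defn}

This is the unordered version of the destabilisation complex of \cite{RWW17}. We write $\EL(R)=\bigcup_n\EL_n(R)$.

\begin{thm}\label{thm:main}
There is an absolute constant $C$ with the following property. Let $R$ be a ring generated by $r$ elements, and suppose that $s\ge 3$ is such that
\begin{enumerate}[(I)]
\item\label{ax1} $\widetilde H_k(X_n;\Q)=0$ whenever $n\ge 2k+s+2$;
\item\label{ax2} the map $\GL_n(R)\to K_1(R)$ is surjective with kernel $\EL_n(R)$ whenever $n\ge s$.
\end{enumerate}
Let $d\ge1$ and $n\ge C(d^2+r+s)$. Then for every unitary representation $M$ of $\EL_n(R)$ and every $q\le d$ we have
\[ H^q(\EL_n(R);M)\cong \Hom\bigl(H_q(\EL(R);\Q),\,M^{\EL_n(R)}\bigr). \]
In particular, $\EL_n(R)$ has property $(T_d)$.
\end{thm}

It is convenient to work with the group $\Gamma_n\subset \GL_n(R)$ generated by $\EL_n(R)$ and the permutation matrices. Even permutation matrices lie in $\EL_n(R)$, so $\EL_n(R)$ has index at most two in $\Gamma_n$. We use the following results in degree one.

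\begin{thm}[Ershov--Jaikin-Zapirain, Kassabov]\label{thm:EJ}
Let $R$ be generated by $x_1,\dots,x_r$, and put $x_0=1$.
\begin{enumerate}[(i)]
\item\label{EJ1} For $n\ge3$ the matrices $e_{ij}(x_a)$ generate $\EL_n(R)$. There is an absolute constant $c>0$ such that, in any unitary representation without nonzero invariant vectors, each vector $u$ is moved by at least $c(n+r)^{-1/2}\|u\|$ by one of these generators.
\item\label{EJ2} The pair $(R^3\rtimes \EL_3(R),R^3)$ has relative property (T).
\end{enumerate}
\end{thm}

Part \ref{EJ1} is \cite[Theorems 1.1 and 6.2]{EJ10}. For part \ref{EJ2} see \cite{Kas07} and \cite[Appendix A]{EJ10}.

\subsection{The spectral sequence}\label{subsec:ss}

Assume Axioms \ref{ax1} and \ref{ax2}, and let $n\ge 2d+s+2$. By Axiom \ref{ax2}, for $s\le m\le n$ the group $\Gamma_m$ is the preimage of $\{\pm1\}\subset K_1(R)$, and $\GL_n(R)=\Gamma_n\cdot\GL_m(R)$. Hence for $p\le d+1$ the group $\Gamma_n$ acts transitively on the ordered $p$-simplices of $X_n$. The pointwise stabiliser $\Gamma_\sigma$ of a $p$-simplex $\sigma$ is conjugate to $\Gamma_{n-p-1}$, and the setwise stabiliser is $\Gamma_\sigma\times\mathfrak S_{p+1}$.

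Let $M$ be a $\C[\Gamma_n]$-module. The action on the $(d+1)$-skeleton of $X_n$ gives a spectral sequence
\begin{equation}\label{eq:ss}
E_1^{p,q}=H^q(\Gamma_{n-p-1}\times\mathfrak S_{p+1};M\otimes\mathrm{sgn}),\qquad 0\le p\le d+1.
\end{equation}
By Axiom \ref{ax1} it converges to $H^{p+q}(\Gamma_n;M)$ for $p+q\le d$. Its edge map is restriction to $\Gamma_{n-1}$.

We think of $E_1^{p,q}$ as the space of equivariant alternating functions which assign to each ordered $p$-simplex $\sigma$ an element of $H^q(\Gamma_\sigma;M)$. The first differential $\delta$ is the alternating sum of the restriction maps. The bottom row is \eqref{eq:intro}.

The following consequence is standard.

\begin{lem}\label{lem:const}
The map $H_d(\Gamma_{n-1};\Q)\to H_d(\Gamma_n;\Q)$ is an isomorphism for $n\ge 2d+s+2$.
\end{lem}

\begin{proof}
Take $M=\C$. The group $\mathfrak S_{p+1}$ centralises $\Gamma_{n-p-1}$, so it acts trivially on $H^q(\Gamma_{n-p-1};\C)$. Thus $E_1^{p,q}=0$ for $p\ge1$, and the edge map is an isomorphism in degree $d$.
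\end{proof}

\subsection{The complex of invariant vectors}

We first show that two coordinate copies of $\Gamma_{n-1}$ have almost orthogonal spaces of invariants. The use of such angles goes back to \cite{DJ02}, and the symmetrisation in the proof is in the spirit of \cite{KKN21}.

\begin{lem}\label{lem:angle}
There is an absolute constant $C_1$ with the following property. Let $n\geq 3$, and let $M$ be a unitary representation of $\Gamma_n$. Let $P$ be the orthogonal projection onto $M^{\Gamma_n}$, and let $P_j$ be the projection onto the vectors fixed by the copy of $\Gamma_{n-1}$ which omits the $j$th coordinate. Then
\[ \|P_1P_2-P\|\le \varepsilon(n):=C_1\frac{n+r}{n^2}. \]
\end{lem}

\begin{proof}
The quotient $\Gamma_n/\EL_n(R)$ is generated by any transposition, so $P_1=P_2=P$ on $M^{\EL_n(R)}$. We may therefore assume that $M^{\EL_n(R)}=0$.

Let $\tau_j$ be the transposition $(1\,j)$, with $\tau_1=1$. Then $P_1P_2=P_1\tau_2P_1\tau_2$, and $P_1\tau_2P_1$ is self-adjoint. So it suffices to bound the real number $\lambda=\langle \tau_2w,w\rangle$ for unit vectors $w\in P_1M$.

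Put $w_j=\tau_jw\in P_jM$. For $i\ne j$ the permutation $\tau_i\tau_j$ does not fix $1$, so it lies in the double coset of $\tau_2$ under the stabiliser of $1$. Hence $\langle w_i,w_j\rangle=\lambda$, and the vector $u=\sum_jw_j$ satisfies
\[ \|u\|^2=n+n(n-1)\lambda. \]
The matrix $e_{ij}(x_a)$ fixes $w_l$ for $l\ne i,j$, so it moves $u$ by at most $4$. Theorem \ref{thm:EJ}\ref{EJ1} now gives $\|u\|^2\le 16c^{-2}(n+r)$. Therefore
\[ -\frac1{n-1}\le\lambda\le\frac{16(n+r)}{c^2\,n(n-1)}. \qedhere\]
\end{proof}

\begin{prop}\label{prop:row}
In the setting of Subsection \ref{subsec:ss}, let $M$ be unitary and let $1\le p\le d$. If $(p+1)\varepsilon(n-p)<1$, then $E_2^{p,0}=0$.
\end{prop}

\begin{proof}
For $f\in E_1^{p,0}$ the number $\|f(\sigma)\|$ does not depend on $\sigma$, and it makes $E_1^{p,0}$ a Hilbert space. Let $P_\sigma$ be the projection onto $M^{\Gamma_\sigma}$. Define an operator $h$ of degree $-1$ by
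\[ (hf)(\sigma)=P_\sigma f(y,\sigma), \]
where $y$ is any vertex such that $(y,\sigma)$ is a simplex. The group $\Gamma_\sigma$ is transitive on such $y$. So $hf$ is well defined, equivariant and alternating.

Let $\sigma$ be a $p$-simplex with faces $\sigma_0,\dots,\sigma_p$. Using the same vertex $y$ for $\sigma$ and for its faces, we find
\[ (\delta hf+h\delta f)(\sigma)=f(\sigma)+\sum_{i=0}^p(-1)^i(P_{\sigma_i}-P_\sigma)f(y,\sigma_i). \]
The group $\Gamma_{\sigma_i}\cong\Gamma_{n-p}$ contains $\Gamma_\sigma$ and $\Gamma_{(y,\sigma_i)}$ as two coordinate copies of $\Gamma_{n-p-1}$, and the second of these fixes $f(y,\sigma_i)$. By Lemma \ref{lem:angle}, each term of the sum has norm at most $\varepsilon(n-p)\|f\|$.

It follows that $\delta h$, as an operator on the closed subspace of cocycles, is at distance less than $1$ from the identity. It is therefore surjective, and every cocycle is a coboundary.
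\end{proof}

\subsection{Restriction is injective}

\begin{prop}\label{prop:inj}
Assume Axioms \ref{ax1} and \ref{ax2}. Let $d\ge1$ and $n\ge 2d+s+2$, and suppose that
\begin{enumerate}[(a)]
\item\label{inj1} $(p+1)\varepsilon(n-p)<1$ for $1\le p\le d$;
\item\label{inj2} $\Gamma_{n-p-1}$ has property $(T_{d-p})$ for $1\le p\le d-1$.
\end{enumerate}
Then $H^d(\Gamma_n;M)\to H^d(\Gamma_{n-1};M)$ is injective for every unitary representation $M$ of $\Gamma_n$.
\end{prop}

\begin{proof}
It suffices to show that $E_2^{p,q}=0$ in \eqref{eq:ss} when $p+q=d$ and $p\ge1$. Put $B=H_q(\Gamma_n;\Q)$. By Lemma \ref{lem:const}, the map $H_q(\Gamma_\sigma;\Q)\to B$ is an isomorphism for every simplex $\sigma$ of dimension at most $p+1$. For such $\sigma$ we have
\[ H^q(\Gamma_\sigma;M)=\Hom(B,M^{\Gamma_\sigma})\oplus H^q\bigl(\Gamma_\sigma;(M^{\Gamma_\sigma})^\perp\bigr). \]
Restriction to smaller stabilisers preserves the first summands, and $\Gamma_n$ acts trivially on $B$. Hence, in degrees $\le p+1$, the first summands form a subcomplex of $E_1^{*,q}$ which is isomorphic to $\Hom(B,E_1^{*,0})$.

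When $\sigma$ has dimension $p$, the second summand vanishes. This follows from \ref{inj2} if $q\ge1$, and it is clear if $q=0$. So $E_2^{p,q}$ is a quotient of $\Hom(B,E_2^{p,0})$, which is zero by Proposition \ref{prop:row}.
\end{proof}

\subsection{Restriction is zero}

The next result does not use the axioms.

\begin{prop}\label{prop:zero}
Let $R$ be a finitely generated ring, let $m,d\ge1$, and put $N=m+3(d+1)$. If $M$ is a unitary representation of $\Gamma_N$ with $M^{\Gamma_N}=0$, then the restriction map $H^d(\Gamma_N;M)\to H^d(\Gamma_m;M)$ is zero.
\end{prop}

We shall find an invertible operator on $M$ which commutes with $\Gamma_m$ and annihilates every restricted class.

\subsubsection{Laplacians and projections}

Let $K$ be a group with a finite generating set, and write $\Delta_K=\sum_g(1-g)^*(1-g)$ for the sum over the generators. In a unitary representation, the kernel of $\Delta_K$ is the space of invariant vectors.

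If $K$ has property (T), then $0$ is an isolated point of the spectrum of $\Delta_K$ in the maximal group $C^*$-algebra $C^*(K)$. So $\Delta_K$ is invertible on any unitary representation without invariant vectors. Moreover, the projection onto the invariants is given by an element $p_K\in C^*(K)$, the Kazhdan projection.

\begin{lem}\label{lem:kunneth}
Let $K_1,\dots,K_k$ be finitely generated groups, and let $V$ be a $\C[K_1\times\dots\times K_k]$-module on which each $\Delta_{K_j}$ acts bijectively. Then $H^q(K_1\times\dots\times K_k;V)=0$ for $q<k$.
\end{lem}

\begin{proof}
We induct on $k$, the case $k=0$ being vacuous. Let $W^q=H^q(K_1\times\dots\times K_{k-1};V)$, which vanishes for $q<k-1$. The operator $\Delta_{K_k}$ is bijective on $W^{k-1}$ and annihilates $K_k$-invariant elements, so $H^0(K_k;W^{k-1})=0$. Now apply the Hochschild--Serre spectral sequence.
\end{proof}

\subsubsection{Opposite parabolic subgroups}

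Put $k=d+1$, and write
\[ R^N=R^m\oplus T,\qquad T=T_1\oplus\dots\oplus T_k,\qquad T_j=R^3. \]
Let $\Gamma_T\cong\Gamma_{3k}$ be the subgroup of $\Gamma_N$ which acts on $T$. The abelian groups
\[ U^+=\Hom_R(T,R^m),\qquad U^-=\Hom_R(R^m,T) \]
embed in $\EL_N(R)$ as block unipotent matrices. Together they generate $\EL_N(R)$, by the relation $[e_{il}(a),e_{lj}(1)]=e_{ij}(a)$.

The decomposition of $T$ gives $U^\pm=U_1^\pm\times\dots\times U_k^\pm$. We put
\[ \Lambda_j^\pm=U_j^\pm\rtimes\EL(T_j), \]
where $\EL(T_j)\cong\EL_3(R)$. For a fixed sign these $k$ subgroups commute with each other, and $\Gamma_m$ normalises each of them.

Each $\Lambda_j^\pm$ has property (T). Indeed, it is the set-theoretic product of $\EL(T_j)$ and $m$ copies of $R^3$, its rows or its columns. The first factor has property (T). The others have relative property (T) by Theorem \ref{thm:EJ}\ref{EJ2}, applied to $R$ or to its opposite ring. An almost invariant unit vector is therefore moved a uniformly small distance by the whole group, and so there is a nonzero invariant vector.

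We may thus define projections
\[ Q^\pm=\prod_{j=1}^k\bigl(1-p_{\Lambda_j^\pm}\bigr)\in C^*(\Gamma_N). \]
They commute with $\Gamma_m$. The next lemma uses spectral measures on the dual of a unipotent radical, a technique due to Burger \cite{Bur91}.

\begin{lem}\label{lem:spectral}
Let $v$ be a vector in a unitary representation of $\Gamma_N$ which is fixed by $\Gamma_T$. If $Q^+v=0$, then $v$ is fixed by $U^+$. If $Q^-v=0$, then $v$ is fixed by $U^-$.
\end{lem}

\begin{proof}
The two cases are alike, and we omit the sign. Let $\pi_j$ be the projection onto the $U_j$-invariant vectors. It commutes with every $\EL(T_i)$, and it agrees with $p_{\Lambda_j}$ on vectors fixed by $\EL(T_j)$. Hence
\[ 0=Qv=\prod_j(1-\pi_j)v. \]
Let $\mu$ be the spectral measure of $v$ on the Pontryagin dual $\widehat U$. The displayed equation says that $\mu(\Omega)=0$, where $\Omega$ is the set of characters which are nontrivial on every $U_j$.

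As an abelian group $U=(R^m)^{3k}$, so a character is a tuple $\chi=(\chi_1,\dots,\chi_{3k})$ of characters of $R^m$. The integral elementary matrices in $\Gamma_T$ act by adding one entry to another, and they preserve $\mu$. If some $\chi_i$ is nonzero, we can add it to each zero entry, and this moves $\chi$ into $\Omega$. So countably many translates of $\Omega$ cover $\widehat U\setminus\{0\}$. Thus $\mu$ is concentrated at $0$, which means that $U$ fixes $v$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:zero}]
Consider the positive element
\[ D=\Delta_{\Gamma_T}+Q^++Q^-+p_{\Gamma_N}\in C^*(\Gamma_N), \]
which commutes with $\Gamma_m$.

We claim that $D$ is invertible. If it is not, then some state vanishes on $D$, and the GNS construction gives a unit vector $v$ which is annihilated by all four summands. This vector is fixed by $\Gamma_T$, and hence by $U^+$ and $U^-$ according to Lemma \ref{lem:spectral}. These subgroups generate $\Gamma_N$, since $\Gamma_T$ contains a transposition. So $v=p_{\Gamma_N}v=0$, a contradiction.

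Now let $\xi\in H^d(\Gamma_N;M)$, and let $x\in H^d(\Gamma_m;M)$ be its restriction. Every operator on $M$ which commutes with $\Gamma_m$ acts on $H^d(\Gamma_m;M)$. We check that each summand of $D$ annihilates $x$.

The projection $p_{\Gamma_N}$ is zero on $M$ by hypothesis. The group $\Gamma_T$ centralises $\Gamma_m$, and it fixes $x$ because inner automorphisms of $\Gamma_N$ fix $\xi$. So $\Delta_{\Gamma_T}x=0$.

Finally, the projection $Q^\pm$ commutes with the group
\[ H=(\Lambda_1^\pm\times\dots\times\Lambda_k^\pm)\rtimes\Gamma_m. \]
Hence $Q^\pm x$ is the restriction of a class in $H^d(H;Q^\pm M)$. No $\Lambda_j^\pm$ has a nonzero invariant vector in $Q^\pm M$, so the Laplacian of each of them is invertible there. By Lemma \ref{lem:kunneth}, the product of the $\Lambda_j^\pm$ has no cohomology with coefficients in $Q^\pm M$ in degrees $\le d$. The Hochschild--Serre spectral sequence then gives $H^d(H;Q^\pm M)=0$, and so $Q^\pm x=0$.

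Thus $Dx=0$. The inverse of $D$ also commutes with $\Gamma_m$, and we conclude that $x=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Choose $C>\max(12,8C_1)$, and put $N(d)=C(d^2+r+s)$. We first show, by induction on $d\ge1$, that $\Gamma_N$ has property $(T_d)$ for all $N\ge N(d)$. The function $N(d)$ is increasing, so only degree $d$ needs to be considered.

Put $m=N-3(d+1)$. We check the hypotheses of Proposition \ref{prop:inj} for every $n>m$. For $1\le p\le d$ we have
\[ n-p\ge N(d)-4d-2\ge \tfrac12N(d). \]
This gives $n\ge 2d+s+2$ and $n-p\geq r$. Consequently
\[ (p+1)\varepsilon(n-p)\le 2d\cdot\frac{2C_1}{n-p}\le\frac{8C_1}{C}<1, \]
which is hypothesis \ref{inj1}. For $1\le p\le d-1$ we have
\[ N(d)-N(d-p)\ge Cpd\ge 3(d+1)+p. \]
So $n-p-1\ge N(d-p)$, and hypothesis \ref{inj2} holds by induction.

It follows that $H^d(\Gamma_N;M)\to H^d(\Gamma_m;M)$ is injective for every unitary $M$. If $M^{\Gamma_N}=0$, then this map is also zero, by Proposition \ref{prop:zero}. Hence $H^d(\Gamma_N;M)=0$, and the induction is complete.

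Now let $n\ge N(d)$. If a unitary representation of $\EL_n(R)$ has no invariant vectors, then neither does the induced representation of $\Gamma_n$. By Shapiro's lemma, $\EL_n(R)$ has property $(T_d)$. So for $q\le d$ and any unitary $M$ we have
\[ H^q(\EL_n(R);M)=H^q(\EL_n(R);M^{\EL_n(R)})=\Hom\bigl(H_q(\EL_n(R);\Q),M^{\EL_n(R)}\bigr). \]
The nontrivial character of $\Gamma_n/\EL_n(R)$, if there is one, has no cohomology in degrees $\le d$. Hence $H_q(\EL_n(R);\Q)\cong H_q(\Gamma_n;\Q)$. By Lemma \ref{lem:const} these groups have stabilised, so they agree with $H_q(\EL(R);\Q)$. \qed

\section{The destabilisation complexes over Leavitt algebras}\label{sec:leavitt}

Throughout this section $R=A\otimes L$, where $A$ is any ring. Such rings have infinite stable rank, so the classical connectivity theorems do not apply. We show directly that the relevant complex is acyclic. The strategy is to shrink the vertices of a cycle until it can be coned off. It is familiar from the study of Thompson-like groups; compare Szymik--Wahl \cite{SW19}.

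\subsection{The complexes}

For an $R$-module $P$, let $Y(P)$ be the simplicial complex whose simplices are the nonempty frames in $P$ which are properly contained in some frame. The link of a simplex is $Y(P')$, where $P'$ is its complement.

The relations of $L$ give $R\cong R^2$. Hence $R\cong R^j$ for all $j\ge1$.

\begin{lem}\label{lem:complement}
If $P\cong R$, then the complement $P'$ of any $p$-simplex of $Y(P)$ is isomorphic to $R$.
\end{lem}

\begin{proof}
The simplex extends to a larger frame, so $P'\cong P''\oplus R$ for some $P''$. Then
\[ P'\cong P''\oplus R\oplus R^{p+1}\cong P'\oplus R^{p+1}\cong P.\qedhere \]
\end{proof}

\begin{lem}\label{lem:general}
For every $x\in R$ we have $t_1^jxs_2^j=t_2^jxs_1^j=0$ for all sufficiently large $j$.
\end{lem}

\begin{proof}
The ring $R$ is spanned by elements $a\otimes uw$, where $u$ is a word in $s_1,s_2$ and $w$ is a word in $t_1,t_2$. Let $j$ exceed the lengths of $u$ and $w$. Then $t_1^ju$ is zero or a positive power of $t_1$, and $ws_2^j$ is zero or a positive power of $s_2$. Their product vanishes because $t_1s_2=0$. The other identity is symmetric.
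\end{proof}

\subsection{The connectivity argument}

\begin{thm}\label{thm:acyclic}
The complex $Y=Y(R)$ is acyclic.
\end{thm}

\begin{proof}
We identify $\Hom_R(R,R)$ with $R$, so that a vertex is a pair $(v,f)$ of elements with $fv=1$. We prove that $\widetilde H_k(Y;\Z)=0$ by induction on $k$. The complex is nonempty, since $\{(s_1,t_1),(s_2,t_2)\}$ is a frame. This is the case $k=-1$.

Let $k\ge0$, and let $z$ be a reduced $k$-cycle with vertices $y_i=(v_i,f_i)$. By Lemma \ref{lem:general} we can choose $j$ so that
\begin{equation}\label{eq:orth}
t_1^jf_is_2^j=t_2^jv_is_1^j=0\qquad\text{for all } i.
\end{equation}
Put $y_i'=(v_is_1^j,\,t_1^jf_i)$. Replacing $y_i$ by $y_i'$ in a frame gives another frame. So $y_i'$ is a vertex, and $\Lk(y_i)\subset\Lk(y_i')$.

We claim that replacing $y_i$ by $y_i'$ in any $k$-cycle does not change its homology class. Write the cycle as $y_i*z_1+z_2$, where $z_1$ is a reduced $(k-1)$-cycle in $\Lk(y_i)$ and $z_2$ does not involve $y_i$. By Lemma \ref{lem:complement} the link is isomorphic to $Y$. So by induction $z_1=\partial b$ for some chain $b$ in $\Lk(y_i)$. Then
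\[ \partial(y_i'*b-y_i*b)=y_i*z_1-y_i'*z_1, \]
which proves the claim.

Making the replacements one at a time, we find that $z$ is homologous to a cycle $z'$ whose vertices are all among the $y_i'$. Consider the two pairs
\[ w_l=(s_2^js_l,\ t_lt_2^j),\qquad l=1,2. \]
By \eqref{eq:orth}, the set $\sigma\cup\{w_1,w_2\}$ is a frame for every simplex $\sigma$ of $z'$. Therefore $z'$ lies in the link of $w_1$, and so it is a boundary.
\end{proof}

\begin{cor}\label{cor:leavitt}
The ring $R$ satisfies Axioms \ref{ax1} and \ref{ax2} with $s=3$. Moreover $\EL_n(R)\cong\EL_3(R)$ for all $n\ge3$.
\end{cor}

\begin{proof}
By Lemma \ref{lem:complement}, a $p$-simplex of $Y(R^n)$ with $p\le n-2$ has complement isomorphic to $R^{n-p-1}$. It is therefore a translate of a subset of the standard frame. So $X_n$ and $Y(R^n)\cong Y$ have the same $(n-2)$-skeleton, and Theorem \ref{thm:acyclic} gives Axiom \ref{ax1}.

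In particular $X_n$ is connected for $n\ge3$. The group $\GL_n(R)$ is transitive on oriented edges, so it is generated by the vertex stabiliser $\GL_{n-1}(R)$ and the transposition of the last two coordinates. Now $\EL_n(R)$ is generated by the block unipotent matrices for the decomposition $R^{n-1}\oplus R$, so it is normalised by $\GL_{n-1}(R)$. The subgroup $\EL_n(R)\GL_{n-1}(R)$ contains the transposition, and is therefore all of $\GL_n(R)$. By induction
\begin{equation}\label{eq:surj}
\GL_n(R)=\EL_n(R)\cdot\GL_2(R)\qquad\text{for } n\ge3.
\end{equation}
This gives the surjectivity in Axiom \ref{ax2}.

For $n,n'\ge3$, an isomorphism $R^{n'-2}\cong R^{n-2}$ induces an isomorphism $\GL_{n'}(R)\cong\GL_n(R)$ which is the identity on $\GL_2(R)$. It matches the block unipotent matrices for $R^2\oplus R^{n'-2}$ with those for $R^2\oplus R^{n-2}$. So it carries $\EL_{n'}(R)$ onto $\EL_n(R)$, which proves the last assertion. It also shows that an element of $\GL_2(R)$ with trivial class in $K_1(R)$ lies in $\EL_n(R)$. Together with \eqref{eq:surj}, this identifies the kernel in Axiom \ref{ax2}.
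\end{proof}

\section{Verifying the axioms}\label{sec:verify}

We now deduce the results of the introduction. The space $B\EL(R)^+$ is simply connected, and its homotopy groups are $K_q(R)$ for $q\ge2$. By the rational Hurewicz theorem,
\begin{equation}\label{eq:hur}
H_q(\EL(R);\Q)=0\ \text{ for } 1\le q\le d\quad\Longleftrightarrow\quad K_q(R)\otimes\Q=0\ \text{ for } 2\le q\le d.
\end{equation}
In the range of Theorem \ref{thm:main}, this condition is therefore equivalent to property $[T_d]$.

\subsection{Rings of finite stable rank}

\begin{proof}[Proof of Theorem \ref{thmA}]
We check the axioms with $s=\sr(R)+2$. Axiom \ref{ax2} is the stability theorem of Bass \cite{Bas64} and Vaserstein \cite{Vas69}, which holds for $n\ge\sr(R)+1$.

By Bass's cancellation theorem, a frame of size $p+1$ in $R^n$ has free complement of rank $n-p-1$ when $n-p-1\ge\sr(R)$. So up to dimension $n-1-\sr(R)$, the complex $X_n$ agrees with the complex of all frames in $R^n$.

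Charney \cite{Cha84} proved that the semisimplicial set of ordered frames in $R^n$ is $\lfloor(n-\sr(R)-2)/2\rfloor$-connected; see also \cite[Section 5.3]{RWW17}. A total order on the vertices exhibits the unordered complex as a retract of the ordered one. This gives Axiom \ref{ax1}. Now apply Theorem \ref{thm:main} and \eqref{eq:hur}, enlarging $C$ if necessary.
\end{proof}

\subsection{Leavitt algebras}

We use the following computation of Ara--Brustenga--Corti\~nas \cite{ABC09}. If $A$ is a regular Noetherian commutative ring, there is a long exact sequence
\[ \cdots\lra K_q(A)\xrightarrow{\ 1-2\ }K_q(A)\lra K_q(A\otimes L)\lra K_{q-1}(A)\lra\cdots, \]
and therefore
\begin{equation}\label{eq:ABC}
K_q(A\otimes L)=0\qquad\text{for all } q.
\end{equation}
We also note that $\Z\to L$ is injective, since $L$ acts on the free abelian group on the set of infinite binary sequences.

\begin{proof}[Proof of Theorem \ref{thmB}]
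The ring $R=A\otimes L$ is finitely generated. By Corollary \ref{cor:leavitt} and Theorem \ref{thm:main}, for each $d$ there is an $n$ such that $\EL_n(R)\cong\EL_3(R)$ has property $(T_d)$.

If $A$ is $\Z$ or $\F_p$, then \eqref{eq:ABC} and \eqref{eq:hur} give property $[T_d]$. In these cases $K_1(R)=0$, so Axiom \ref{ax2} gives $\EL_3(R)=\GL_3(R)\cong\GL_1(R)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
Every countable group embeds in a finitely generated infinite simple group $H$ \cite{Sch76}. Put $R=\Z[H]\otimes L$. Then $H$ embeds in $\GL_1(R)\subset\GL_3(R)$. It is perfect, so it has trivial image in $K_1(R)$. By Axiom \ref{ax2} it lies in $\EL_3(R)$, and Theorem \ref{thmB} applies.
\end{proof}

\subsection{Kazhdan's question}

Consider the ring and ideal
\[ \widetilde A=\begin{pmatrix}\Z&\Z[x]&\Z[x]\\0&\Z[x]&\Z[x]\\0&0&\Z\end{pmatrix},\qquad
J=\begin{pmatrix}0&0&\Z[x]\\0&0&0\\0&0&0\end{pmatrix}, \]
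and put $A=\widetilde A/J$. Write $\epsilon_{ij}$ for the matrix units. The ring $\widetilde A$ is generated by $\epsilon_{11}$, $\epsilon_{22}$, $x\epsilon_{22}$, $\epsilon_{12}$ and $\epsilon_{23}$. The point of the construction, as in \cite{Abe79}, is that $\widetilde A$ acts on $J$ only through the integers in the two outer corners.

\begin{prop}\label{prop:notFP}
Let $B$ be $\Z$ or $L$, and let $n\ge3$. Then $G=\EL_n(A\otimes B)$ is not of type $\FP_2(\Q)$.
\end{prop}

\begin{proof}
The group $\widetilde G=\EL_n(\widetilde A\otimes B)$ is finitely generated, and it surjects onto $G$. Since $J^2=0$, the kernel $Z$ is a subgroup of the additive group of $n\times n$ matrices over $J\otimes B=B[x]\epsilon_{13}$. Conjugation by an element of $\widetilde G$ multiplies such a matrix on the left and on the right by matrices over $B$. So we have an inclusion of $\Q[G]$-modules
\[ Z\otimes\Q\subset\bigoplus_{j\ge0}x^j\,\mathrm{Mat}_n(B\otimes\Q), \]
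in which each summand is a submodule. For every $j$ the group $Z$ contains the elementary matrix $e_{12}(x^j\epsilon_{13})$, which gives a nonzero element of the $j$th summand. Hence $Z\otimes\Q$ is not a finitely generated $\Q[G]$-module.

Choose a surjection onto $\widetilde G$ from a free group $F$ of finite rank $l$, and let $F'$ be the kernel of $F\to G$. There is an exact sequence
\[ 0\lra H_1(F';\Q)\lra\Q[G]^l\lra\Q[G]\lra\Q\lra0. \]
If $G$ were of type $\FP_2(\Q)$, then $H_1(F';\Q)$ would be finitely generated, by Schanuel's lemma. But this module surjects onto $Z\otimes\Q$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmD}]
Let $R=A\otimes L$ and $G=\EL_3(R)$. The group $G$ is finitely generated, and by Proposition \ref{prop:notFP} it is not of type $\FP_2(\Q)$.

The $K$-theory of a triangular matrix ring is the sum of the $K$-theories of its two diagonal rings \cite{BK86}. Applying this twice, and then using \eqref{eq:ABC}, we obtain
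\[ K_q(R)\cong K_q(L)\oplus K_q(\Z[x]\otimes L)\oplus K_q(L)=0. \]
By Corollary \ref{cor:leavitt}, Theorem \ref{thm:main} and \eqref{eq:hur}, the group $G$ has property $[T_d]$ for every $d$.
\end{proof}

\begin{rem}
For a fixed $d$, Kazhdan's question can be answered without Section \ref{sec:leavitt}. The quotient of $A$ by a nilpotent ideal is $\Z\times\Z[x]\times\Z$, so $A$ has finite stable rank. By Theorem \ref{thmA} and Proposition \ref{prop:notFP}, for large $n$ the group $\EL_n(A)$ has property $(T_d)$ and is not of type $\FP_2(\Q)$.
\end{rem}

\end{document}
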